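\documentclass[11pt,letterpaper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{defn}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}

\title{Linear homological waists of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed arithmetic hyperbolic $d$-manifold of simplest type has a tower of finite covers $M_i$ with the following property. For every PL map from $M_i$ to an $m$-dimensional simplicial complex and every $0<k<d-m$, some fiber has $k$-th rational Betti number at least $c\cdot\vol(M_i)$, where $c>0$ does not depend on $i$. Both the order of growth and the range of degrees are optimal. The proof combines high dimensional expanders with a local form of the chain truncation that Avramidi and Delzant used to count cells.
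\end{abstract}

\maketitle

\section{Introduction}

This paper asks how much homology a fiber must have when a closed hyperbolic manifold is mapped to a space of lower dimension. In dimension three there is a sharp answer. On the congruence covers of an arithmetic hyperbolic $3$-manifold, every Morse function has a level set whose first Betti number is proportional to the volume (see \cite{lackenby,gromov1,guth}). Guth \cite{guth} asked what remains of this in higher dimension and codimension, singling out maps from arithmetic hyperbolic $7$-manifolds to $\R^2$.

Avramidi and Delzant \cite{ad2} gave an answer in terms of cells, extending the case $k=1$ due to Gromov \cite{gromov1}. If $M^d$ is a closed hyperbolic manifold of large injectivity radius $r$ and $0<k<d-m$, then every PL map $M\to\R^m$ has a fiber that needs at least a constant times $r/\log r$ cells of dimension $k$. This bound is smaller than the logarithm of the volume, and it does not bound Betti numbers. They also showed that no bound in terms of volume can hold for all hyperbolic manifolds.

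We prove that, along suitable towers, the three-dimensional picture persists in every dimension, codimension and degree. Throughout, $b_k$ is the $k$-th rational Betti number, and a map is {\it PL} if it is simplicial for some triangulations of its domain and range.

\begin{theorem}
\label{main}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type and of dimension $d\geq 3$. There are a constant $c>0$ and a tower of finite connected covers $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$ of unbounded volume with the following property. If $p:M_i\to Z$ is a PL map to a simplicial complex of dimension $m$, then for every $0<k<d-m$ there is a point $z\in Z$ with
$$
b_k(p^{-1}(z))\geq c\cdot\vol(M_i).
$$
\end{theorem}

A cell structure has at least $b_k$ cells of dimension $k$, so this is also a linear cellular waist inequality. It applies to stable smooth maps, which are triangulable \cite{verona}. In Guth's case $d=7$, $Z=\R^2$, it gives linear lower bounds for each of $b_1,\dots,b_4$.

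The proof uses only one property of $M$. Following Gaifullin \cite{gaifullin}, call a closed, connected, oriented smooth $d$-manifold a {\it URC-manifold} if, for every connected space $X$ and every class in $H_d(X;\Z)$, some non-zero multiple of the class is the image of the fundamental class of a finite connected cover of the manifold.

\begin{theorem}
\label{general}
Let $M$ be a URC-manifold of dimension $d\geq3$. There are $c>0$ and a tower of finite connected covers $M_i\to M$, of degrees $n_i\to\infty$, with the following property. If $p:M_i\to Z$ is a PL map and $\dim Z=m\leq d-2$, then the closures of the sets
$$
\{z\in Z\mid b_k(p^{-1}(z))\geq c\,n_i\},\qquad 0<k<d-m,
$$
have a point in common.
\end{theorem}

Gaifullin found hyperbolic URC-manifolds in dimensions at most four, using compact right-angled polytopes. We need them in all dimensions, and obtain them by combining his argument with a theorem of Groves and Manning \cite{grovesmanning}.

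\begin{theorem}
\label{urc}
Every closed orientable arithmetic hyperbolic manifold of simplest type is a URC-manifold.
\end{theorem}

This implies the conjecture of Kotschick and L\"oh \cite{kotschickloh} that hyperbolic manifolds dominate all closed oriented manifolds, although here it serves only as a tool. Theorems \ref{general} and \ref{urc}, applied to an orientable cover of $M$, give Theorem \ref{main}. At an arbitrarily small cost one can also make the injectivity radius large.

\begin{corollary}
\label{injcor}
Let $M$ be as in Theorem \ref{main} and let $f$ be a positive function tending to infinity. There is a tower of finite covers $M_i$ of $M$, with injectivity radius tending to infinity, that satisfies the conclusion of Theorem \ref{main} with the lower bound $\vol(M_i)/f(\vol(M_i))$.
\end{corollary}

\begin{proof}
Given $M_{i-1}$, use residual finiteness to choose a finite cover of it with injectivity radius at least $i$. Apply Theorem \ref{main} to this cover, and let $M_i$ be a term of the resulting tower with $f(\vol(M_i))\geq1/c$.
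\end{proof}

\begin{remark}
Theorem \ref{general} applies to all closed orientable hyperbolic $3$-manifolds, since these are URC-manifolds by a theorem of Sun \cite{sun}.
\end{remark}

\begin{remark}
Our towers are constructed for the purpose. We make no claim about congruence towers.
\end{remark}

Homological waists were introduced by Gromov \cite{gromov2}, who estimated them by cup products and produced manifolds of a fixed dimension on which every real function has a homologically large level set. Alagalingam \cite{alagalingam} obtained sharp results for tori by a filling argument. For recent waist inequalities in which fibers are measured by their volume, see \cite{badersauer} and \cite{fraczyklowe}.

\subsection*{Strategy of the proof of Theorem \ref{general}}
We borrow from \cite{ad2} the idea of truncating the chain complexes of all fibers at degree $k$. There, the truncation is made possible by the freedom theorem for ideals in group rings \cite{ad1}. We use instead a local observation: if $b_k$ of a fiber is small compared to the volume, then in most bounded regions of the manifold its $k$-cycles can be moved away from the center of the region.

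\subsubsection*{First step (section \ref{expanders})} We start from a tower of high dimensional expanders $K$. A version of Gromov's overlap argument \cite{gromov2} shows that an augmented chain map from $K$ to a complex of small dimension cannot be sparse.

\subsubsection*{Second step (section \ref{tori})} We place a torus over each simplex of $K$. A manifold is {\it marked} by $K$ if it receives a local, equivariant chain map from the $(d-1)$-skeleton of the resulting complex.

\subsubsection*{Third step (section \ref{truncation})} Suppose a marked manifold has a map all of whose fibers have small $b_k$. We show that most of the locally truncated fibers are free complexes over a regular local ring. The tori have no low degree cohomology with free coefficients, and this lets us construct a sparse chain map out of $K$, contradicting the first step.

\subsubsection*{Last step (sections \ref{cycles} and \ref{proofgeneral})} By Poincar\'e duality, the existence of a marking is equivalent to a problem of realizing one $d$-dimensional homology class. A URC-manifold solves this problem in a finite cover.

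\vspace{0.2cm}
Theorem \ref{urc} is proved in section \ref{hyperbolic}. Section \ref{examples} contains examples showing that Theorem \ref{main} is sharp.

\subsection*{Notation} Fix $d\geq3$. Chains and homology have rational coefficients unless others are shown. The augmentation is denoted by $\varepsilon$, and a chain map is {\it augmented} if it commutes with $\varepsilon$. Principal covers are allowed to be disconnected.

\section{Chain maps out of an expander\label{expanders}}

For a finite simplicial complex $K$, let $|K|$ be its number of vertices. For a cochain $a$, let $|a|$ be the number of simplices on which $a$ is non-zero.

\begin{defn}
Let $L\geq1$. A finite, connected, pure simplicial complex $K$ is an $L$-expander if, for every finite dimensional $\Q$-vector space $V$ and every $1\leq j\leq d-2$, each cocycle $a\in C^j(K;V)$ is of the form $\delta b$ with $|b|\leq L|a|$.
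\end{defn}

It will be important that $L$ does not depend on $V$.

\begin{theorem}[\cite{garland,lsv,diksteindinur}]
\label{hdx}
There are a locally finite, pure simplicial complex $\cB$, a group $\Lambda$ acting freely on its simplices with finitely many orbits, normal subgroups $\Lambda\supset\Lambda_1\supset\Lambda_2\supset\cdots$ of finite but unbounded index, and a constant $L$, such that each $K_i=\Lambda_i\backslash\cB$ is a simplicial complex covered by $\cB$ and is an $L$-expander.
\end{theorem}

\begin{proof}
Let $\cB$ be the $d$-dimensional building of $\mathrm{PGL}_{d+1}(\mathbb F_q((t)))$ with $q$ large. Take for the $K_i$ a tower of the congruence quotients constructed by Lubotzky, Samuels and Vishne \cite{lsv}, starting at a sufficiently deep level. Garland's theorem \cite{garland} gives $H^j(K_i;V)=0$ for $0<j<d$.

By Theorem 1.1 of Dikstein and Dinur \cite{diksteindinur}, which builds on \cite{evrakaufman,kaufmanmass}, there is $h>0$ with the following property. For every $i$, every abelian group $V$ and every $l<d-1$, each $b\in C^l(K_i;V)$ is within weighted Hamming distance $h^{-1}\mathrm{wt}(\delta b)$ of a cocycle. Since the links in $K_i$ are those of $\cB$, the weights are comparable to normalized counting measure, uniformly in $i$. Now write a given cocycle as $\delta b$, and subtract from $b$ a nearest cocycle.
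\end{proof}

Let $\cP$ be the poset of simplices of a finite simplicial complex of dimension at most $m\leq d-2$, and let $T$ be the order complex of $\cP$. For a simplex $\tau=[\rho_0<\dots<\rho_j]$ of $T$, write $\min\tau=\rho_0$. The following lemma is a variant of Gromov's filling argument (\cite{gromov2}, see also \cite{dkw}). Vector valued cochains allow us to dispense with any assumption on the local structure of the target.

\begin{lemma}
\label{overlap}
Let $K$ be an $L$-expander and $\phi:C_*(K)\to C_*(T)$ an augmented chain map. Suppose that for each $\rho\in\cP$ there is a set $B(\rho)$ of at most $w$ simplices of $K$, such that $\tau$ occurs in $\phi(\sigma)$ only if $\sigma\in B(\min\tau)$. Then
$$
|K|\leq (m+1)(2^{m+1}L)^m\,w.
$$
\end{lemma}

\begin{proof}
Identify each simplex of $T$ with its dual cochain. Put $w_m=w$ and $w_j=w+2^{m+1}Lw_{j+1}$. By descending induction on $j$, we define for each $j$-simplex $\tau$ a cochain
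$$
a(\tau)=\phi^*\tau-h(\delta\tau)\in C^j(K)
$$
and, if $j\geq1$, a cochain $h(\tau)$ with $\delta h(\tau)=a(\tau)$. We extend $h$ linearly. We require, for each $\rho$, that the $a(\tau)$ with $\dim\tau=j$ and $\min\tau=\rho$ be supported on a common set of at most $w_j$ simplices, and the corresponding $h(\tau)$ on a common set of at most $Lw_j$ simplices.

Suppose this has been done above degree $j$. Then $\delta h(\delta\tau)=\phi^*\delta\tau$, so $a(\tau)$ is a cocycle. Every simplex occurring in $\delta\tau$ has minimum at most $\rho=\min\tau$, and there are fewer than $2^{m+1}$ such elements of $\cP$. This gives the bound on the supports of the $a(\tau)$. For fixed $\rho$, these cocycles are the coordinates of a single vector valued cocycle $a$ with $|a|\leq w_j$. If $j\geq1$, write $a=\delta b$ with $|b|\leq Lw_j$, and let the $h(\tau)$ be the coordinates of $b$.

For a vertex $\tau$, the cocycle $a(\tau)$ is a constant function on $K$. The sum of all vertices of $T$ is the cocycle $1$, so $\sum_\tau a(\tau)=\phi^*1=1$. Hence some $a(\tau)$ is a non-zero constant, and $|K|\leq w_0\leq(m+1)(2^{m+1}L)^mw$.
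\end{proof}

\section{A complex of tori\label{tori}}

\subsection{The construction}
Let $K$ be a locally finite, pure simplicial complex. Give each top dimensional simplex $\alpha$ its own copy of $\Z^{d-1}$, and set
$$
G=\bigoplus_\alpha\Z^{d-1},\qquad G_\sigma=\bigoplus_{\alpha\supset\sigma}\Z^{d-1}
$$
for each simplex $\sigma$ of $K$. The group $G_\sigma$ is both a subgroup and a quotient of $G$. Its rank is finite and at least $d-1$. If $\sigma'$ is a face of $\sigma$, then $G_\sigma\subset G_{\sigma'}$. Therefore
$$
Y=\bigcup_\sigma\ \sigma\times(G+G_\sigma\otimes\R)\ \subset\ K\times(G\otimes\R)
$$
is a cell complex whose cells are products of simplices and unit cubes. The group $G$ acts freely on $Y$, and the quotient has a torus with fundamental group $G_\sigma$ over each point of the open simplex $\sigma$.

Let $A^\sigma\subset C_*(Y)$ be the free $\Q[G]$-module spanned by the cells over the open simplex $\sigma$. Then
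$$
C_*(Y)=\bigoplus_\sigma A^\sigma,\qquad \partial A^\sigma\subset\bigoplus_{\sigma'\subset\sigma}A^{\sigma'}.
$$
Discarding the terms with $\sigma'\neq\sigma$ makes $A^\sigma$ into a chain complex.

Let $R_\sigma$ be the localization of $\Q[G_\sigma]$ at the augmentation ideal. It is a regular local ring with residue field $\Q$. The projection $G\to G_\sigma$ makes it a $\Q[G]$-algebra, and for $\sigma'\subset\sigma$ the projection $G_{\sigma'}\to G_\sigma$ induces a map of $\Q[G]$-algebras $R_{\sigma'}\to R_\sigma$.

\begin{lemma}
\label{vanishing}
Let $F$ be a complex of finitely generated free $R_\sigma$-modules concentrated in degrees $0,\dots,d-2$. Then every $\Q[G]$-linear chain map $A^\sigma\to F$ is null-homotopic.
\end{lemma}

\begin{proof}
Let $j=\dim\sigma$. Up to sign and a shift by $j$, the complex $A^\sigma$ is induced from the Koszul resolution of $\Q$ over $\Q[G_\sigma]$. Filtering $F$ by degree, we see that it is enough to have $H^{q-j}(G_\sigma;F_q)=0$ for every $q$. If $g_1,\dots,g_r$ is a basis of $G_\sigma$, then $g_1-1,\dots,g_r-1$ is a regular sequence in $R_\sigma$. So $H^l(G_\sigma;R_\sigma)=0$ for $l<r$. Finally, $q-j\leq d-2<r$.
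\end{proof}

\subsection{Markings}
Now assume that $K$ is finite.

\begin{defn}
Let $M$ be a closed triangulated manifold, possibly disconnected. A $\nu$-marking of $M$ by $K$ consists of a principal $G$-cover $\widehat M\to M$, an augmented $\Q[G]$-linear chain map
$$
s:C_{\leq d-1}(Y)\to C_*(\widehat M),
$$
and a subcomplex $\Omega_\sigma\subset M$, called a core, for each simplex $\sigma$ of $K$. We require the following.
\begin{enumerate}
\item\label{nested} If $\sigma'\subset\sigma$, then $\Omega_{\sigma'}\subset\Omega_\sigma$. For each $\sigma$, there are at most $\nu$ simplices $\sigma'$ such that $\Omega_{\sigma'}$ meets $\Omega_\sigma$.
\item\label{support} The chains in $s(A^\sigma_{\leq d-1})$ are supported over $\Omega_\sigma$.
\item\label{trivial} The $G_\sigma$-cover of $M$ obtained from $\widehat M$ by the projection $G\to G_\sigma$ is trivial over $M\setminus\Omega_\sigma$.
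\end{enumerate}
\end{defn}

Since $s$ is augmented, all cores are non-empty. So (\ref{nested}) implies that each simplex of $K$ is contained in at most $\nu$ simplices.

\begin{proposition}
\label{key}
Suppose that $M$ has a $\nu$-marking by an $L$-expander $K$, and put
$$
c_0=\big((d-1)(2^{d-1}L)^{d-2}\,2^{d-1}\nu^2\big)^{-1}.
$$
If $p:M\to Z$ is a PL map and $\dim Z=m\leq d-2$, then the closures of the sets $\{z\mid b_k(p^{-1}(z))\geq c_0|K|\}$, for $0<k<d-m$, have a point in common.
\end{proposition}

\section{Local truncation of the fibers\label{truncation}}

This section proves Proposition \ref{key}. Put $n=c_0|K|$ and suppose that the conclusion fails. Replacing $Z$ by the image of $p$, we may assume that $Z$ is compact, of dimension at most $m$. For $0<k<d-m$, let $O_k$ be the interior of the set of points $z$ with $b_k(p^{-1}(z))<n$. Our assumption says that the $O_k$ cover $Z$.

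\subsection{The diagram of fibers}
Choose triangulations such that $p$ is simplicial and every simplex of $Z$ lies in some $O_k$. Let $\cP$ be the poset of closed simplices of the barycentric subdivision of $Z$, and let $T$ be its order complex. For $\rho\in\cP$, put
$$
U_\rho=p^{-1}(\rho),\qquad k(\rho)=\max\{k\mid\rho\subset O_k\}.
$$
If $\rho\leq\rho'$, then $U_\rho\subset U_{\rho'}$ and $k(\rho)\geq k(\rho')$.

\begin{lemma}
\label{smallbetti}
For every $\rho\in\cP$ we have $b_{k(\rho)}(U_\rho)<n$.
\end{lemma}

\begin{proof}
The vertices of $\rho$ are the barycenters of a chain of simplices of $Z$. Let $\zeta$ be the smallest of these simplices and $z$ its barycenter. A point $x\in U_\rho$ is uniquely a convex combination $\sum t_vx_v$ inside its carrier simplex, where the $t_v$ are the non-zero barycentric coordinates of $p(x)$ and $p(x_v)=v$. All vertices of $\zeta$ occur in this sum. Keep the $x_v$ fixed and move the $t_v$ linearly to the coordinates of $z$. This is a deformation retraction of $U_\rho$ onto $p^{-1}(z)$, and $z\in O_{k(\rho)}$.
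\end{proof}

Subdivide the chosen triangulation of $M$ so that every $U_\rho$ is a subcomplex, and call the result $\mathcal M$. Let $M_\sigma$ be the union of the closed simplices of $\mathcal M$ that meet $\Omega_\sigma$. It is a neighborhood of $\Omega_\sigma$, and it increases with $\sigma$. We take $\mathcal M$ so fine that $M_\sigma$ and $M_{\sigma'}$ are disjoint whenever the corresponding cores are. Put
$$
X_{\sigma,\rho}=M_\sigma\cap U_\rho.
$$

\subsection{Essential pairs}
Call the pair $(\sigma,\rho)$ {\it essential} if the map
$$
H_{k(\rho)}(X_{\sigma,\rho})\longrightarrow H_{k(\rho)}(X_{\sigma,\rho},\,X_{\sigma,\rho}\setminus\Omega_\sigma)
$$
is non-zero. Let $B(\rho)$ be the set of simplices $\sigma$ of $K$ for which there is an essential pair $(\sigma',\rho')$ with $\sigma'\subset\sigma$ and $\rho'\leq\rho$. The condition $\sigma\in B(\rho)$ is preserved if we enlarge $\sigma$ or $\rho$.

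\begin{lemma}
\label{count}
The set $B(\rho)$ has fewer than $2^{m+1}\nu^2n$ elements.
\end{lemma}

\begin{proof}
Fix $\rho$, and write $U=U_\rho$ and $k=k(\rho)$. Among the $\sigma$ with $(\sigma,\rho)$ essential, choose a maximal family $\sigma_1,\dots,\sigma_l$ with pairwise disjoint cores. By excision, there is a $k$-cycle $c_j$ in $X_{\sigma_j,\rho}$ that is non-zero in $H_k(U,U\setminus\Omega_{\sigma_j})$. It is zero in $H_k(U,U\setminus\Omega_{\sigma_{j'}})$ for $j'\neq j$, because it misses $\Omega_{\sigma_{j'}}$. So the $c_j$ are independent in $H_k(U)$, and $l<n$ by Lemma \ref{smallbetti}.

By maximality, fewer than $\nu n$ simplices form an essential pair with $\rho$. This holds for each of the fewer than $2^{m+1}$ faces of $\rho$, and each simplex of $K$ lies in at most $\nu$ simplices.
\end{proof}

\subsection{The truncated complexes}
From now on, chains in $M$ are simplicial chains of the barycentric subdivision of $\mathcal M$. Consider the complex
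$$
C_*(X_{\sigma,\rho};R_\sigma)=R_\sigma\otimes_{\Q[G]}C_*(\widehat X_{\sigma,\rho}),
$$
where the hat denotes the preimage in $\widehat M$. Let $\overline C(\sigma,\rho)$ be its quotient by all chains of degree at least $k(\rho)$ and their boundaries. It is concentrated in degrees less than $k(\rho)$.

\begin{lemma}
\label{free}
If $(\sigma,\rho)$ is not essential, then $\overline C(\sigma,\rho)$ is a complex of finitely generated free $R_\sigma$-modules.
\end{lemma}

\begin{proof}
Write $X=X_{\sigma,\rho}$, $R=R_\sigma$ and $k=k(\rho)$. The only module to be examined is $Q=C_{k-1}(X;R)/\partial C_k(X;R)$. Extend this presentation to a free resolution of $Q$ by mapping a free module onto the $k$-cycles of $C_*(X;R)$. Tensoring with the residue field gives
$$
\mathrm{Tor}_1^R(\Q,Q)=\mathrm{coker}\big(H_k(X;R)\to H_k(X;\Q)\big).
$$
Since the pair is not essential, every class in $H_k(X;\Q)$ comes from $X\setminus\Omega_\sigma$. Over this set the local system $R$ is trivial, by condition (\ref{trivial}) of a marking. So the class lifts to $H_k(X;R)$, and the cokernel is zero. A finitely generated module over a Noetherian local ring is free if its first Tor with the residue field vanishes.
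\end{proof}

For $\sigma'\subset\sigma$ and $\rho\leq\rho'$, the inclusion of spaces and the map $R_{\sigma'}\to R_\sigma$ induce a chain map $\overline C(\sigma',\rho)\to\overline C(\sigma,\rho')$. It is well defined because $k(\rho)\geq k(\rho')$, and these maps are compatible with composition. We assemble them into complexes
$$
D^\sigma=\bigoplus_{\tau\in T}\overline C(\sigma,\min\tau)\otimes\tau,\qquad
\partial(x\otimes\tau)=\partial x\otimes\tau+(-1)^{\deg x}x\otimes\partial\tau.
$$
In the last term, $x$ is pushed forward to $\overline C(\sigma,\min\tau')$ for each face $\tau'$ of $\tau$. Since $k(\rho)-1+m\leq d-2$,
\begin{equation}
\tag{*}\label{length}
D^\sigma\text{ is concentrated in degrees }0,\dots,d-2.
\end{equation}
There are $\Q[G]$-linear chain maps $D^{\sigma'}\to D^\sigma$ for $\sigma'\subset\sigma$. They are compatible with the $G$-invariant chain maps
$$
\pi_\sigma:D^\sigma\to C_*(T),\qquad x\otimes\tau\mapsto\varepsilon(x)\tau,
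$$
which we use to augment $D^\sigma$.

Let $E^\sigma\subset D^\sigma$ be the sum of the terms with $\sigma\in B(\min\tau)$. By the monotonicity of this condition, $E^\sigma$ is a subcomplex and $E^{\sigma'}$ maps to $E^\sigma$ for $\sigma'\subset\sigma$. By Lemma \ref{free},
\begin{equation}
\tag{**}\label{quotientfree}
D^\sigma/E^\sigma\text{ is a complex of finitely generated free }R_\sigma\text{-modules.}
\end{equation}

\subsection{A deformation}
A {\it system} is a family $f$ of $\Q[G]$-linear maps $A^\sigma\to D^\sigma$, all of the same degree. For $a\in\bigoplus_{\sigma'\subset\sigma}A^{\sigma'}$, we obtain an element $f(a)\in D^\sigma$ by applying $f$ to each component and pushing forward. A {\it chain system} is a system of degree zero that commutes with the augmentations and satisfies $\partial f(a)=f(\partial a)$ in $D^\sigma$ for all $a\in A^\sigma$. If $f$ is a chain system and $h$ is a system of degree one, then $f-\partial h-h\partial$ is a chain system.

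\begin{lemma}
\label{system}
There is a chain system.
\end{lemma}

\begin{proof}
The map $s$ is defined using the triangulation that came with the marking. Compose it with a subdivision and with the equivariant lift of a simplicial approximation of the identity of $M$. The result takes values in the chains we are now using, and it sends $A^\sigma_{\leq d-1}$ to chains supported over $M_\sigma$.

For a simplex $\mu$ of $\mathcal M$, or a lift of one to $\widehat M$, let $r(\mu)$ be the smallest $\rho\in\cP$ such that $\mu$ lies over $U_\rho$. The map $r$ preserves order. So the Alexander--Whitney formula
$$
[\mu_0<\dots<\mu_j]\ \longmapsto\ \sum_{l=0}^j\,[\mu_0<\dots<\mu_l]\otimes[r(\mu_l)\leq\dots\leq r(\mu_j)]
$$
defines an equivariant chain map $C_*(\widehat M)\to C_*(\widehat M)\otimes C_*(T)$, with degenerate simplices set to zero. In the $l$-th term, the first factor lies in $\mu_l$, and hence over $U_{r(\mu_l)}$. The formula therefore induces augmented chain maps $C_*(\widehat M_\sigma)\to D^\sigma$, compatible with passing to faces of $\sigma$.

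Composing with $s$ defines $f$ in degrees at most $d-1$. By (\ref{length}), $f$ vanishes in degree $d-1$. So its extension by zero to higher degrees is a chain system.
\end{proof}

\begin{lemma}
\label{deform}
There is a chain system $f$ with $f(A^\sigma)\subset E^\sigma$ for every $\sigma$.
\end{lemma}

\begin{proof}
Start with any chain system, and treat the simplices of $K$ in order of dimension. When we reach $\sigma$, the inclusion already holds for its proper faces. So $f$ induces a chain map $A^\sigma\to D^\sigma/E^\sigma$. This map is null-homotopic, by (\ref{length}), (\ref{quotientfree}) and Lemma \ref{vanishing}.

Since $A^\sigma$ is free over $\Q[G]$, a null-homotopy lifts to a map $h:A^\sigma\to D^\sigma$ of degree one. Extend $h$ by zero to a system, and replace $f$ by $f-\partial h-h\partial$. Now $f(A^\sigma)\subset E^\sigma$, and $f$ has changed only at simplices containing $\sigma$.
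\end{proof}

\subsection*{End of the proof of Proposition \ref{key}}
Take $f$ as in Lemma \ref{deform}. The complex $K\times\{0\}$ is a subcomplex of $Y$, so
$$
\phi(\sigma)=\pi_\sigma f(\sigma\times\{0\})
$$
defines an augmented chain map $C_*(K)\to C_*(T)$. By the definition of $E^\sigma$, a simplex $\tau$ occurs in $\phi(\sigma)$ only if $\sigma\in B(\min\tau)$. Lemmas \ref{overlap} and \ref{count} give
$$
|K|<(m+1)(2^{m+1}L)^m\,2^{m+1}\nu^2n\leq n/c_0=|K|,
$$
a contradiction.\qed

\section{From cycles to chain maps\label{cycles}}

We now show that the finite covers of a URC-manifold receive chain maps from all complexes of smaller dimension.

\begin{proposition}
\label{realize}
Let $M$ be a URC-manifold of dimension $d$ and let $\cG$ be a group. Let $C$ be a complex of finitely generated free $\Q[\cG]$-modules, concentrated in degrees $0,\dots,d-1$, with a chain map $\varepsilon$ to the trivial module $\Q$. Then there are a finite connected cover $M_0$ of $M$, a principal $\cG$-cover $\widehat M_0\to M_0$, and an augmented $\Q[\cG]$-linear chain map $C\to C_*(\widehat M_0)$.
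\end{proposition}

\begin{proof}
Consider the dual complex $C'_q=\mathrm{Hom}_{\cG}(C_{d-q},\Q[\cG])$, made into a complex of left modules in the usual way. It is free and concentrated in degrees $1,\dots,d$. Its complex of coinvariants is $\mathrm{Hom}_{\cG}(C_{d-*},\Q)$, in which $\varepsilon$ is a $d$-cycle.

Let $W$ be the simplicial vector space, with linear $\cG$-action, that corresponds to $C'$ under the Dold--Kan equivalence. It is connected because $C'_0=0$, and $\pi_*W=H_*(C')$. Projecting to $W$ and evaluating formal linear combinations of its simplices gives a surjective equivariant chain map
$$
e:C_*(E\cG\times W)\to C'.
$$

We claim that $e$ remains surjective on homology after passing to coinvariants. This follows from a standard weight argument. Let $\psi$ be induced by multiplication by $2$ on $W$, so that $e\psi=2e$. The Pontryagin algebra $H_*(W)$ is the free graded commutative algebra on $\pi_*W$ \cite{milnormoore}, and $\psi$ acts by $2^l$ on products of $l$ generators. The map $e_*$ is the identity on $\pi_*W$, and it kills the other eigenspaces of $\psi$. So $H_*(\ker e)$ is the sum of the eigenspaces with $l\neq1$, and $\psi-2$ is a quasi-isomorphism of $\ker e$.

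Since $C'$ is free, $\ker e$ is a non-negatively graded complex of projective modules. Hence $\psi-2$ is a chain homotopy equivalence of $\ker e$, and it is invertible on $H_*((\ker e)_{\cG})$. The connecting homomorphism $H_*(C'_{\cG})\to H_{*-1}((\ker e)_{\cG})$ is killed by $\psi-2$, so it vanishes. This proves the claim.

Choose a class in $H_d(E\cG\times_{\cG}W)$ that maps to $\varepsilon$. A non-zero multiple of it is represented by a finite connected cover $M_0$ of $M$. Pull back the $\cG$-cover $E\cG\times W$ to $M_0$ and compose with $e$. We obtain an equivariant chain map $u:C_*(\widehat M_0)\to C'$ that, on coinvariants, sends the fundamental cycle to $\lambda\varepsilon$ for some $\lambda\neq0$.

The dual of $u$ maps $C_j$ to the finitely supported cochains $C_c^{d-j}(\widehat M_0)$. Follow it by the cap product with the locally finite fundamental cycle of $\widehat M_0$. With the usual signs, this is an equivariant chain map $C\to C_*(\widehat M_0)$. For $x\in C_0$, the augmentation of the image of $x$ is the value of the cochain $u^*x$ on the fundamental cycle, which is $\lambda\varepsilon(x)$. Dividing by $\lambda$ finishes the proof.
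\end{proof}

\section{Proof of Theorem \ref{general}\label{proofgeneral}}

Let $\cB$, $\Lambda$ and $K_i=\Lambda_i\backslash\cB$ be as in Theorem \ref{hdx}. Apply the construction of section \ref{tori} to $\cB$, and denote the results by $\widetilde G$, $\widetilde G_\sigma$, $\widetilde Y$ and $\widetilde A^\sigma$. The group $\Lambda$ freely permutes the summands of $\widetilde G$. The semidirect product $\cG=\widetilde G\rtimes\Lambda$ acts freely on the cells of $\widetilde Y$, with finitely many orbits. So Proposition \ref{realize} gives a finite cover $M_0$ of $M$, a principal $\cG$-cover $\widehat M_0$, and an augmented equivariant chain map
$$
\widetilde s:C_{\leq d-1}(\widetilde Y)\to C_*(\widehat M_0).
$$
Put $N=\widetilde G\backslash\widehat M_0$ and $N_i=\Lambda_i\backslash N$. Then $N$ is a principal $\Lambda$-cover of $M_0$, and $N_i$ is a principal $\Lambda/\Lambda_i$-cover.

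\begin{lemma}
\label{marking}
There is a number $\nu$ such that, for every $i$, the manifold $N_i$ has a $\nu$-marking by $K_i$.
\end{lemma}

\begin{proof}
Lift the vertices of $N$ to $\widehat M_0$, equivariantly for $\Lambda\subset\cG$. Comparing these lifts along edges gives a cocycle $\omega\in C^1(N;\widetilde G)$ that classifies the cover $\widehat M_0\to N$ and satisfies $\omega(\lambda e)=\lambda\omega(e)$. There are finitely many orbits of edges, each value of $\omega$ has finitely many non-zero coordinates, and $\Lambda$ permutes the summands freely. So each coordinate of $\omega$ is supported on finitely many edges.

For a simplex $\sigma$ of $\cB$, let $\Omega_\sigma$ be the smallest subcomplex of $N$ that contains, for every face $\sigma'\subset\sigma$,
\begin{itemize}
\item the projections of the supports of the chains in $\widetilde s(\widetilde A^{\sigma'}_{\leq d-1})$, and
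\item all simplices having an edge on which the $\widetilde G_{\sigma'}$-component of $\omega$ is non-zero.
\end{itemize}
These subcomplexes are finite, they increase with $\sigma$, and $\Omega_{\lambda\sigma}=\lambda\Omega_\sigma$. Since $\Lambda$ acts freely on $N$ and has finitely many orbits of simplices in $\cB$, there is a bound $\nu$ for the number of $\sigma'$ such that $\Omega_{\sigma'}$ meets a given $\Omega_\sigma$.

The group $G$ associated with $K_i$ is the group of $\Lambda_i$-coinvariants of $\widetilde G$. Divide $\widetilde Y$, $\widehat M_0$ and $\widetilde s$ by the kernel of the resulting homomorphism $\widetilde G\rtimes\Lambda_i\to G$. Because $\cB\to K_i$ is a covering, the quotient of $\widetilde Y$ is the complex $Y$ associated with $K_i$. The quotient of $\widehat M_0$ is a principal $G$-cover of $N_i$, classified by the image of $\omega$. The map $\widetilde s$ descends to an augmented chain map $s$.

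Take as cores the images of the $\Omega_\sigma$ in $N_i$. Conditions (\ref{nested}) and (\ref{support}) are inherited from $N$. Condition (\ref{trivial}) holds because the $G_\sigma$-component of the classifying cocycle vanishes on every simplex that is not contained in the core of $\sigma$.
\end{proof}

The components of $N_i$ are permuted transitively by $\Lambda/\Lambda_i$. Choose components $M_i\subset N_i$ that form a tower. Given a PL map $p:M_i\to Z$, map each component of $N_i$ to its own copy of $Z$ by a copy of $p$. Proposition \ref{key} applies to this map, and gives the conclusion of Theorem \ref{general} with the lower bound $c_0|K_i|$.

The degree $n_i$ of $M_i\to M$ is at most $[\Lambda:\Lambda_i]$ times the degree of $M_0\to M$. So it is at most a constant times $|K_i|$, and $c_0|K_i|\geq c\,n_i$ for some $c>0$. Finally, taking $Z$ to be a point gives $b_1(M_i)\geq c_0|K_i|\to\infty$, so $n_i\to\infty$.\qed

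\section{Proof of Theorem \ref{urc}\label{hyperbolic}}

We use two published results. For the first, let $\Pi\subset\R^d$ be the permutohedron, centered at the origin. Its facets can be colored with $d$ colors so that facets which meet have different colors. Gluing copies of $\Pi$ according to this coloring gives a closed manifold
$$
M_\Pi=(\Pi\times(\Z/2)^d)/\!\sim,
$$
which is oriented by reversing the orientation of the copies of odd parity.

\begin{theorem}[\cite{gaifullin}, Theorem 3.1 and Proposition 1.4]
\label{tomei}
The manifold $M_\Pi$ is a URC-manifold. So is every closed, connected, oriented manifold that has a finite cover mapping to a URC-manifold with non-zero degree.
\end{theorem}

\begin{theorem}[\cite{grovesmanning}, Theorem F]
\label{filling}
Let a hyperbolic group $\Gamma$ act cocompactly on a $\mathrm{CAT}(0)$ cube complex $\Sigma$, with quasiconvex, virtually special cell stabilizers. Then there is a normal subgroup $\Gamma_0$ such that $\Gamma_0\backslash\Sigma$ is a $\mathrm{CAT}(0)$ cube complex, and $\Gamma/\Gamma_0$ is hyperbolic and acts on it properly and cocompactly.
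\end{theorem}

By definition, a closed arithmetic hyperbolic manifold of simplest type is commensurable with $\Delta\backslash\Hy^d$ for a lattice $\Delta$ of the following form. We take an anisotropic quadratic form
$$
q=-a_0x_0^2+a_1x_1^2+\dots+a_dx_d^2
$$
over a totally real number field, of signature $(d,1)$ at one real place and definite at the others. Then $\Delta$ is the group of isometries of $\Hy^d$ given by matrices over the ring of integers that preserve $q$. By Theorem \ref{tomei}, it is enough to find a finite index subgroup of $\Delta$ whose quotient is an oriented manifold mapping to $M_\Pi$ with non-zero degree.

\subsection{Mirrors}
We use the orthogonal arrangement of Charney and Davis \cite{charneydavis}. Its dual cube complex was also used, together with \cite{grovesmanning}, by Lafont and Ruffoni \cite{lafontruffoni}.

Let $\Gamma\subset\Delta$ be the principal congruence subgroup of level $3$. It is torsion-free and preserves orientation. For $1\leq j\leq d$, the reflection $r_j$ in the hyperplane $H_j=\{x_j=0\}$ lies in $\Delta$. Call the $\Gamma$-translates of the $H_j$ {\it mirrors}. They form a locally finite family that is invariant under
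$$
\langle\Gamma,r_1,\dots,r_d\rangle=\Gamma\rtimes(\Z/2)^d.
$$
Point stabilizers in this group embed in $(\Z/2)^d$. So two distinct mirrors that meet are orthogonal, and they are translates of different $H_j$. An element of $\Gamma$ that preserves a mirror preserves its sides, since a translate of the $j$-th basis vector is not congruent to its negative modulo $3$.

The reflections in the mirrors generate a right-angled Coxeter group. Let $\Sigma$ be its Davis complex \cite{davis}. This is a $d$-dimensional $\mathrm{CAT}(0)$ cube complex, with one $j$-cube for each codimension $j$ face of the tiling of $\Hy^d$ cut out by the mirrors. The group $\Gamma$ acts cocompactly on $\Sigma$, and an element that preserves a cube fixes it pointwise.

The stabilizer of a cube acts cocompactly on the corresponding face, which is convex. So it is quasiconvex in $\Gamma$. The group $\Gamma$ is virtually special \cite{bhw,hw2}, and hence so are its quasiconvex subgroups \cite{hw1}. Let $\Gamma_0$ be given by Theorem \ref{filling}, and put
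$$
\overline\Sigma=\Gamma_0\backslash\Sigma,\qquad V=\Gamma_0\backslash\Hy^d.
$$
Then $\overline\Sigma$ is a locally finite, Gromov hyperbolic $\mathrm{CAT}(0)$ cube complex, and $V$ is an oriented hyperbolic manifold.

Choose $\eta>0$ less than half the minimal distance between disjoint mirrors. The mirrors at distance less than $\eta$ from a point $x\in\Hy^d$ are mutually orthogonal, and they determine a cube of $\Sigma$ at the chamber of $x$. Identify this cube with $[-\eta,\eta]^j$, and send $x$ to the point whose coordinates are the signed distances from $x$ to these mirrors. This defines a continuous equivariant map $\Hy^d\to\Sigma$ under which the preimages of the hyperplanes are the mirrors. It descends to a map
$$
\pi:V\to\overline\Sigma,
$$
which is proper because $\Gamma/\Gamma_0$ acts properly and cocompactly on both sides. The point $H_1\cap\dots\cap H_d$ maps to the center $o$ of a $d$-cube. The point $o$ has exactly one preimage in $V$, and $\pi$ is a local homeomorphism there.

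\subsection{A large chamber}
The rest of the proof adapts Gaifullin's argument for negatively curved small covers \cite{gaifullin}. Identify $\partial\Pi$ with $S^{d-1}$ by radial projection. Choose $\theta>0$ so small that
\begin{itemize}
\item any family of facets of $\Pi$ that all meet one ball of radius $\theta$ in $S^{d-1}$ has a common point, and
\item the $\theta$-neighborhood of each facet lies in an open hemisphere.
\end{itemize}

Let $v:\overline\Sigma\setminus\{o\}\to S^{d-1}$ send $x$ to the initial direction of the geodesic $[o,x]$. Hyperplanes are convex. So if $x$ and $x'$ lie on a hyperplane at distance at least $R$ from $o$, then hyperbolicity keeps the geodesics $[o,x]$ and $[o,x']$ a bounded distance apart for a time $R-O(1)$. By the $\mathrm{CAT}(0)$ inequality, the angle between them is $O(1/R)$. Fix $R$ such that $v(h)$ has diameter less than $\theta$ for every hyperplane $h$ missing the open ball $B(o,R)$.

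Let $\overline P$ be the intersection of all closed half-spaces containing this ball. Its points are separated from $o$ only by the finitely many hyperplanes that meet the ball, so $\overline P$ is compact. Let $\cH$ be the finite set of hyperplanes that meet $\overline P$ and miss the ball. Hyperplanes of $\overline\Sigma$ do not cross themselves. Therefore $P=\pi^{-1}(\overline P)$ is a compact hyperbolic manifold with right-angled corners, whose boundary is the union of the sets $P_h=P\cap\pi^{-1}(h)$ for $h\in\cH$. Distinct local faces at a point belong to distinct $P_h$. For each $h\in\cH$, choose a facet $F(h)$ of $\Pi$ that meets $v(h)$.

\begin{lemma}
There is a map $f:(P,\partial P)\to(\Pi,\partial\Pi)$ of degree $\pm1$ such that $f(P_h)\subset F(h)$ for all $h\in\cH$.
\end{lemma}

\begin{proof}
For $x\in P$, let $\Pi_x$ be the intersection of $\Pi$ with the facets $F(h)$ for which $x\in P_h$. It is convex, and it is non-empty by the first condition on $\theta$. Moreover, $\Pi_x\subset\Pi_{x'}$ for all $x'$ near $x$. So a partition of unity produces a continuous map with $f(x)\in\Pi_x$ for all $x$.

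On $P_h$, both $f$ and $v\pi$ take values in the $\theta$-neighborhood of $F(h)$. So they are nowhere antipodal on $\partial P$, and hence they are homotopic there. The map $v\pi$ extends over the complement in $P$ of the single point $\pi^{-1}(o)$, and it has degree $\pm1$ on a small sphere around that point. Thus it has degree $\pm1$ on $\partial P$.
\end{proof}

Now reflect $P$ in its faces to form
$$
M'=(P\times(\Z/2)^{\cH})/\!\sim,
$$
oriented by parity. This is a closed hyperbolic manifold with an atlas whose transition maps lie in $\Delta$. So each of its components is the quotient of $\Hy^d$ by a finite index subgroup of $\Delta$.

Sending $h$ to the color of $F(h)$ defines a homomorphism $(\Z/2)^{\cH}\to(\Z/2)^d$ that preserves parity. Together with $f$, it induces a map $M'\to M_\Pi$ whose degree is, up to sign, the order of the kernel of this homomorphism. Some component of $M'$ therefore maps to $M_\Pi$ with non-zero degree. This proves Theorem \ref{urc}, and with it Theorem \ref{main}.\qed

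\section{Examples\label{examples}}

We close by testing the hypotheses and the conclusion of Theorem \ref{main}.

\subsection{The order of growth} Fix a PL map $M\to\R^m$ and compose it with a covering of degree $n$. Each fiber of the composition is an $n$-fold cover of a fiber of the original map, so it has a cell structure with $O(n)$ cells. Hence no tower satisfies a lower bound that grows faster than the volume.

\subsection{The range of degrees} A closed connected manifold of dimension $d\geq3$ has a Morse function with one minimum, one maximum, and distinct critical values arranged in order of index. Its level sets are connected and have $b_{d-1}\leq2$. So the degrees $k=0$ and $k=d-m$ cannot be included, already for $m=1$.

\subsection{Connected fibers} Collapsing each component of each fiber of a PL map $M_i\to\R^m$ to a point gives a PL map to a complex of dimension at most $m$. Since Theorem \ref{main} allows arbitrary complexes as targets, the linear lower bound is attained on a single connected component of a fiber.

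\subsection{The choice of tower} The cyclic covers in section 6.1 of \cite{ad2} have unbounded volume and admit maps to $\R$ with bounded fibers. So Theorem \ref{main} fails for general towers.

Nor can the function $f$ be removed from Corollary \ref{injcor}. If the injectivity radius tends to infinity, then $b_1(M_i)/\vol(M_i)\to0$ by \cite{abbgnrs}, and the linear bound fails for $m=0$ and $k=1$. For $m\geq1$ and $d\geq4$, we do not know whether congruence towers satisfy a linear bound.

\end{document}
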